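\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Order of vanishing on hyperbolic surfaces]
{Small scale mass and the order of vanishing of eigenfunctions on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every eigenfunction of frequency $\la$ on a compact hyperbolic surface vanishes to order at most $C\la\log\log\la/\log\la$. This improves the Donnelly--Fefferman bound $C\la$, and also the bound $\la(\log\la)^{-1/4+\ep}$ that was known along subsequences of full density. A bound $o(\la/\log\la)$ would improve B\'erard's estimate on multiplicities. The result follows from an explicit form of the Dyatlov--Jin theorem, uniform in the frequency and the radius: the $L^2$ norm of a normalized eigenfunction on a ball of radius $r$ is at least $\exp(-r^{-C/r})$. We also obtain improved doubling estimates, and the correct order of the nodal length in all balls of radius at least $\log\log\la/\log\la$.
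\end{abstract}

\maketitle

\section{Introduction}

Donnelly and Fefferman \cite{DF} proved that on a compact Riemannian manifold an eigenfunction of frequency $\la$ vanishes to order at most $C\la$. This is sharp on the round sphere, but one expects much less in negative curvature. On negatively curved surfaces, Hezari \cite{He} lowered the bound to $\la(\log\la)^{-1/4+\ep}$ by means of the small scale quantum ergodicity theorems of \cite{Han, HeRi}. These theorems leave out a subsequence of density zero, and their range of scales dictates the exponent $\frac14$. In this article we treat all eigenfunctions of a compact hyperbolic surface, and we replace $\frac14$ by $1-o(1)$. One cannot go beyond the exponent $1$ without improving the multiplicity bound of B\'erard \cite{Be} (see Remark \ref{Berard}).

Let $X$ be a compact connected surface of constant curvature $-1$ without boundary, and let $\Delta$ be its positive Laplace--Beltrami operator. Eigenfunctions are always assumed to be non-zero. We say that an eigenfunction $\psi$ has \emph{frequency} $\la>0$ if $\Delta\psi=(\frac14+\la^2)\psi$. The geodesic ball of radius $r$ about $p$ is denoted by $B_r(p)$.

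\subsection{Main tool: an uncertainty principle for sparse spectra}

Our results rest on the following inequality of Logvinenko--Sereda type. The logarithm of its constant is essentially the measure $m$ of the spectrum, and it depends only weakly on the diameter of the spectrum.

\begin{lem}\label{Sparse}
Let $m\geq1$ be an integer, $L\geq 1$ and $0<\ep\leq\frac14$. Let $E\subset\R$ be a measurable set such that every interval of length $\frac14$ contains an interval of length $\ep$ lying in $E$. If $f\in L^2(\R)$ and $\hat f$ vanishes outside a union of $m$ intervals of length $1$ contained in $[-L,L]$, then
$$
\|f\|_{L^2(\R)}\leq\Big(\frac{18\,mL}{\ep}\Big)^{3m}\|f\|_{L^2(E)}.
$$
\end{lem}

We apply this to the boundary values of an eigenfunction, and obtain a lower bound on its mass in every ball.

\begin{theo}\label{Mass}
There exists $C$, depending only on $X$, such that for every eigenfunction $\psi$ of $\Delta$, every $p\in X$ and every $0<r\leq\frac12$,
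\begin{equation}\label{MassEq}
\|\psi\|_{L^2(B_r(p))}\geq\exp\big(-r^{-C/r}\big)\,\|\psi\|_{L^2(X)}.
\end{equation}
\end{theo}

No relation between $r$ and the eigenvalue is assumed in this theorem, so we are free to let $r$ shrink as the frequency grows.

\subsection{Improved order of vanishing and doubling estimates}

For $\la\geq10$ we put
$$
r(\la)=\frac{\log\log\la}{\log\la}.
$$
The following is our main result.

\begin{theo}\label{Vanishing}
There exist $C,\rho_0>0$, depending only on $X$, with the following property. If $\psi$ is an eigenfunction of frequency $\la\geq10$ and $p\in X$, then the order of vanishing of $\psi$ at $p$ satisfies
\begin{equation}\label{OrderEq}
\operatorname{ord}_p\psi\leq C\,\frac{\la\log\log\la}{\log\la}.
\end{equation}
More generally, for all $0<\rho\leq\rho_0$,
\begin{equation}\label{DoublingEq}
\sup_{B_{2\rho}(p)}|\psi|\leq e^{C\la\max(\rho,\,r(\la))}\sup_{B_\rho(p)}|\psi|.
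\end{equation}
\end{theo}

\subsection{Nodal length in small balls}

By \cite{DF} the total nodal length is comparable to $\la$. The doubling estimate gives the corresponding statement in each ball of radius at least $r(\la)$.

\begin{cor}\label{Nodal}
There exist $c,C,\rho_1>0$, depending only on $X$, such that for every real eigenfunction $\psi$ of frequency $\la\geq10$, every $p\in X$ and all $\rho$ with $r(\la)\leq\rho\leq\rho_1$,
$$
c\la\rho^2\leq\operatorname{length}\big(\{\psi=0\}\cap B_\rho(p)\big)\leq C\la\rho^2 .
$$
\end{cor}

\subsection{Remarks}

\begin{rema}\label{Berard}
On a surface, vanishing to order at least $N$ at a given point amounts to $2N-1$ linear conditions on an eigenspace (see (\ref{Circle}) below). Hence (\ref{OrderEq}) bounds the multiplicities by $C\la\log\log\la/\log\la$. Up to the factor $\log\log\la$, this is the bound $C\la/\log\la$ that follows from \cite{Be}, which to our knowledge is still the best one for a general compact hyperbolic surface. We do not know how to remove the factor $\log\log\la$, and we do not claim that (\ref{MassEq}) or (\ref{OrderEq}) gives the true order of magnitude.
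\end{rema}

\begin{rema}
The radius $r(\la)$ arises as follows. A ball of radius $r$ is hit by a proportion of about $r$ of the geodesics per unit time. To use Lemma \ref{Sparse} we need the proportion of geodesics that miss the ball to be a fixed power of $r$. This takes time $Cr^{-1}\log(1/r)$, and the time available is a multiple of $\log\la$.
\end{rema}

\begin{rema}
Our proof uses the representation of eigenfunctions by boundary values, so it applies only in constant curvature. Lemma \ref{Sparse} is one-dimensional, and this restricts us to surfaces.
\end{rema}

\subsection{Background on lower bounds for the mass of eigenfunctions}

Dyatlov and Jin \cite{DJ18} proved that $\|\psi\|_{L^2(\Omega)}\geq c_\Omega\|\psi\|_{L^2(X)}$ for each fixed non-empty open set $\Omega$. With Nonnenmacher \cite{DJN} they extended this to variable negative curvature. By the argument of \cite{He}, these results give $\operatorname{ord}_p\psi=o(\la)$, without a rate. The strategy of \cite{DJ18} is that the geodesics which avoid $\Omega$ in the future, and those which avoid it in the past, form two porous sets in Fourier dual variables. One then applies the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. We keep this geometric idea. However, we use exact computations with Gaussians in place of the semiclassical calculus, because we need errors that are exponentially small and uniform in $r$.

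Jin and Zhang \cite{JZ} made the exponent of \cite{BD} explicit, and pointed out that this should give explicit lower bounds for semiclassical measures. The recent preprint \cite{FUP} gives an elementary proof of the fractal uncertainty principle with a better dependence on the porosity. We do not use these results, and we claim no priority for the uncertainty inequalities of Section \ref{UPSection}, which we prove in the form that we need. Logvinenko--Sereda inequalities for unions of intervals go back to Kovrijkine \cite{Ko}, whose constant is independent of $L$ but doubly exponential in $m$. Lemma \ref{Sparse} is a continuous analogue of the fact that a non-zero function with $m$ frequencies on a cyclic group cannot vanish at $m$ consecutive points. This fact is used for discrete uncertainty principles in \cite{DJ17, BF}.

\subsection{Notation}

We write $D=-i\partial$ and $\hat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$. The positive constants $c$ and $C$ depend at most on $X$ and may change from line to line. After passing to a double cover we may assume that $X=\Lambda\backslash\HH$, where $\HH$ is the upper half plane and $\Lambda$ is a lattice in $G=\mathrm{PSL}_2(\R)$. For $z\in\HH$ and $B\subset X$, we write $z\in B$ when the image of $z$ in $X$ lies in $B$. The Haar measure $dg$ on $\Lambda\backslash G$ is normalized so that for each $z\in \HH$ the map $g\mapsto gz$ sends it to the area measure of $X$.

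\section{Proof of the uncertainty principle}\label{UPSection}

We construct a finite difference operator with very short steps which turns $f$ into a function concentrated near a single frequency. The modulus of such a function varies slowly, so it cannot be small on $E$.

\begin{proof}[\textbf{Proof of Lemma \ref{Sparse}}]
Assume $\|f\|_{L^2}=1$. Put $\tau=\ep/(9mL)$ and $y(\xi)=\tau^{-1}\sin(\tau\xi)$. On $[-L,L]$ we have $\frac12\leq y'\leq1$. Let $\mu$ be the image of $|\hat f(\xi)|^2d\xi$ under $y$. It is a probability measure without atoms, carried by $m$ intervals of length at most $1$ contained in $Y=y([-L,L])\subset[-L,L]$. Write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$.

We claim that there are $y_0\in Y$ and a monic polynomial $Q$ of degree at most $2m$, with all its zeros in $Y$, such that
\begin{equation}\label{Filter}
\|Q\|_\mu\geq1\qquad\text{and}\qquad\|(y-y_0)Q\|_\mu\leq\|Q\|_\mu .
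\end{equation}
Let $p_0=1,p_1,p_2,\dots$ be the monic orthogonal polynomials of $\mu$. Recall (see \cite{Sz}) that $p_j$ has $j$ simple zeros, all in $Y$, and that it has the least norm among monic polynomials of degree $j$.

Suppose first that $\|p_j\|_\mu\leq\|p_{j-1}\|_\mu$ for some $1\leq j\leq2m$, and take the least such $j$. Then $\|p_{j-1}\|_\mu\geq1$. Let $y_0$ be a zero of $p_j$ and put $Q=p_j/(y-y_0)$. Since $\|Q\|_\mu\geq\|p_{j-1}\|_\mu\geq\|p_j\|_\mu$, we get (\ref{Filter}).

If there is no such $j$, then $\|p_{2m}\|_\mu\geq1$. For two consecutive zeros $a<b$ of $p_{2m+2}$, the polynomial $Q=p_{2m+2}/((y-a)(y-b))$ is monic of degree $2m$. Thus $\|Q\|_\mu\geq1$, and by orthogonality
\begin{equation}\label{Orth}
\int(y-a)(y-b)\,Q^2\,d\mu=0 .
\end{equation}
In particular $\mu((a,b))>0$. There are $2m+1$ such intervals $(a,b)$. If all of them were longer than $1$, then each of the $m$ intervals carrying $\mu$ would meet at most two of them, which is impossible. So we can choose $a,b$ with $b-a\leq1$. With $y_0=\frac{a+b}2$, equation (\ref{Orth}) says that $\|(y-y_0)Q\|_\mu=\frac{b-a}2\|Q\|_\mu$. This proves the claim.

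Now put $F=Q(y(D))f$, and let $\xi_0\in[-L,L]$ satisfy $y(\xi_0)=y_0$. Since $|\xi-\xi_0|\leq2|y(\xi)-y_0|$ on $[-L,L]$, we obtain from (\ref{Filter})
\begin{equation}\label{Flat}
\|F\|_{L^2}\geq1,\qquad\|(D-\xi_0)F\|_{L^2}\leq2\|F\|_{L^2}.
\end{equation}
Partition $\R$ into intervals $I$ of length $\frac14$. In each $I$ choose an interval of length $\ep$ lying in $E$, and let $I'$ be its middle third. Integrating the derivative of $e^{-i\xi_0x}F$, we see that for $x\in I$ and $x'\in I'$
$$
|F(x)|\leq|F(x')|+|I|^{1/2}\|(D-\xi_0)F\|_{L^2(I)} .
$$
Therefore
$$
\|F\|_{L^2(I)}\leq\Big(\frac3{4\ep}\Big)^{1/2}\|F\|_{L^2(I')}+\frac14\|(D-\xi_0)F\|_{L^2(I)}.
$$
Let $E'$ be the union of the intervals $I'$. Taking the $\ell^2$ norm over $I$ and using (\ref{Flat}), we get $1\leq(3/\ep)^{1/2}\|F\|_{L^2(E')}$.

Finally, $y(D)f(x)=\frac1{2i\tau}(f(x+\tau)-f(x-\tau))$, and the zeros of $Q$ have modulus at most $L\leq\tau^{-1}$. So $F$ is a linear combination of translates of $f$ by at most $2m\tau\leq\ep/3$, and the moduli of the coefficients add up to at most $(2/\tau)^{2m}$. Hence $\|F\|_{L^2(E')}\leq(18mL/\ep)^{2m}\|f\|_{L^2(E)}$, and the lemma follows.
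\end{proof}

We now deduce the form in which the lemma will be used. Let $\ell\geq7$ be an integer and put
\begin{equation}\label{Parameters}
\nu=3^{-\ell},\qquad L=\nu^{-40/\nu}.
\end{equation}
We call a measurable set $E\subset\R$ \emph{$\nu$-thick} if every interval $I$ with $\frac14\leq|I|\leq L$ contains an interval of length $2\nu|I|$ lying in $E$.

\begin{prop}\label{UP}
If $E^+$ and $E^-$ are $\nu$-thick, then for all $f\in L^2(\R)$
$$
\|f\|_{L^2(\R)}\leq e^{\nu^6L}\Big(\|f\|_{L^2(E^+)}+\|\hat f\|_{L^2(E^-)}\Big)+e^{\nu^6L}\,\|\hat f\|_{L^2(|\xi|>L)}.
$$
\end{prop}

\begin{proof}
By a triadic interval we mean one of the form $[k3^j,(k+1)3^j)$ with $j,k\in\Z$. Let $I$ be triadic with $\nu^{-2}\leq|I|\leq L$, and call its triadic subintervals of length $\nu^2|I|$ its \emph{cells}. We claim that a proportion at least $\nu\ell/2$ of the cells lie in $E^-$.

To see this we proceed in stages $i=0,\dots,\ell-1$. At stage $i$, in each of the $3^i$ triadic intervals $I'\subset I$ of length $3^{-i}|I|$, we mark one triadic interval of length $\nu|I'|$ lying in $E^-$. Before stage $i$ we have marked $(3^i-1)/2$ intervals. Each of them has length at most $\nu|I|\leq3^{-i}|I|$, so it lies in a single $I'$. Thus at least half of the intervals marked at stage $i$ are disjoint from all the earlier ones, and the marked set grows in measure by at least $\nu|I|/2$. Every marked interval is a union of cells, so the claim follows.

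Apply the claim to $[-L,0)$ and $[0,L)$, then to their cells not contained in $E^-$, and so on. After $20/\nu$ steps the cells have length $1$, and the number of those remaining is at most
$$
2L(1-\nu\ell/2)^{20/\nu}\leq2Le^{-10\ell}\leq2\nu^9L=:m .
$$
Write $f=f_1+f_2$, where $\hat f_1$ is the restriction of $\hat f$ to the remaining cells. Then
$$
\|f_2\|_{L^2}\leq\|\hat f\|_{L^2(E^-)}+\|\hat f\|_{L^2(|\xi|>L)}.
$$
Lemma \ref{Sparse} with $\ep=\nu/2$ gives $\|f_1\|_{L^2}\leq K\|f_1\|_{L^2(E^+)}$, where
$$
K=(72\nu^8L^2)^{3m}\leq L^{6m}=\exp\big(480\,\nu^8L\log(1/\nu)\big)\leq\exp(480\,\nu^7L).
$$
Hence $\|f\|_{L^2}\leq K\|f\|_{L^2(E^+)}+(K+1)\|f_2\|_{L^2}$. Since $\nu\leq3^{-7}$, we have $K+1\leq e^{\nu^6L}$.
\end{proof}

\section{Boundary values and a local $L^2$ estimate}

\subsection{Boundary values of eigenfunctions}

The material in this subsection is standard (see \cite{Hel, Ze}), and we recall it to fix the normalizations. Let $\la>0$ and $s=\frac12+i\la$. For $z\in\HH$, $k\in\Z$ and $b\in\R$ put
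$$
w_z(b)=\frac{b-z}{b-\bar z},\qquad e_{z,k}(b)=\frac1{\sqrt\pi}\Big(\frac{\Im z}{|b-z|^2}\Big)^sw_z(b)^k .
$$
For each $z$, the functions $e_{z,k}$ form an orthonormal basis of $L^2(\R)$. The space
$$
\mathcal V=\{e_{z,0}\cdot(u\circ w_z):u\in C^\infty(S^1)\},
$$
with the topology of $C^\infty(S^1)$, does not depend on $z$, and the Schwartz space embeds continuously in it. The group $G$ acts on $\mathcal V$ by $(g^{-1}\cdot\phi)(b)=|g'(b)|^s\phi(gb)$, and this action preserves the $L^2$ norm. We have $g\cdot e_{z,k}=\omega^ke_{gz,k}$, where $\omega=\omega(g,z)$ has modulus one. On the stabilizer of $z$, the map $g\mapsto\omega$ is an isomorphism onto the unit circle.

Let $\psi$ be an eigenfunction of frequency $\la$, viewed as a bounded function on $\HH$. By Helgason's theorem \cite[Introduction, \S4]{Hel}, there is a unique continuous linear functional $T$ on $\mathcal V$ such that
$$
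\psi(z)=T(e_{z,0})\qquad\text{for all }z\in\HH .
$$
By uniqueness, $T$ is invariant under $\Lambda$. We can therefore define functions on $\Lambda\backslash G$ and on $X$ by
$$
\psi_k(g)=T(g\cdot e_{i,k}),\qquad A_k(z)=|T(e_{z,k})| .
$$
Note that $|\psi_k(g)|=A_k(gi)$.

Let $z(\rho,\theta)$ be the point with polar coordinates $(\rho,\theta)$ about $i$, so that $w_i(z(\rho,\theta))=\eta e^{i\theta}$ with $\eta=\tanh(\rho/2)$. Then
$$
e_{z(\rho,\theta),0}=e_{i,0}\,(1-\eta^2)^s\,|1-\eta e^{-i\theta}w_i|^{-2s}.
$$
The binomial series gives $e_{z(\rho,\theta),0}=\sum_k\Phi_{\la,k}(\rho)e^{-ik\theta}e_{i,k}$, where $\Phi_{\la,-k}=\Phi_{\la,k}$ and for $k\geq0$
\begin{equation}\label{Phi}
\Phi_{\la,k}(\rho)=\frac{(s)_k}{k!}\,\eta^k(1-\eta^2)^s\,{}_2F_1(s,s+k;k+1;\eta^2).
\end{equation}
Consequently
\begin{equation}\label{Circle}
\frac1{2\pi}\int_0^{2\pi}\psi\big(gz(\rho,\theta)\big)e^{ik\theta}\,d\theta=\Phi_{\la,k}(\rho)\,\psi_k(g).
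\end{equation}

If $\psi'$ is another eigenfunction with a positive frequency, then
\begin{equation}\label{Isometry}
\langle\psi_k,\psi'_k\rangle_{L^2(\Lambda\backslash G)}=\langle\psi,\psi'\rangle_{L^2(X)} .
\end{equation}
Indeed, averaging over the stabilizer of $z'$ and using (\ref{Circle}) with $k=0$, we get
$$
\int\psi(gz)\overline{\psi'(gz')}\,dg=\Phi_{\la,0}(d(z,z'))\langle\psi,\psi'\rangle=\langle e_{z,0},e_{z',0}\rangle\langle\psi,\psi'\rangle .
$$
Now let $z$ and $z'$ run over a small circle about $i$, and take the $k$-th Fourier coefficient in each of them. This gives (\ref{Isometry}), both sides being zero when the frequencies differ.

Finally let $\phi\in\mathcal V$ and $z\in\HH$, and let $B\subset X$ be measurable. We expand $\phi$ in the basis $e_{z,k}$ and apply Parseval's formula on the stabilizer of $z$. The result is
\begin{equation}\label{Unfold}
\int_{\{g:\,gz\in B\}}|T(g\cdot\phi)|^2\,dg=\sum_{k\in\Z}|\langle\phi,e_{z,k}\rangle|^2\int_BA_k^2 .
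\end{equation}
By (\ref{Isometry}) we have $\int_XA_k^2=\|\psi\|^2_{L^2(X)}$. In particular
\begin{equation}\label{Total}
\int_{\Lambda\backslash G}|T(g\cdot\phi)|^2\,dg=\|\phi\|^2_{L^2(\R)}\|\psi\|^2_{L^2(X)} .
\end{equation}

\subsection{The local estimate}

We show that when $|k|$ is at most a small multiple of $\la r$, the mass of $A_k$ near $p$ is controlled by the mass of $\psi$ on $B_r(p)$, with no loss in $\la$. We first need the size of the radial functions.

\begin{lem}\label{Radial}
If $\la\geq1$, $\la^{-1}\leq\rho\leq1$ and $|k|\leq\la\rho/2$, then
$$
|\Phi_{\la,k}(\rho)|\leq C(\la\rho)^{-1/2}\qquad\text{and}\qquad\max_{[\rho,\,\rho+\la^{-1}]}|\Phi_{\la,k}|\geq c(\la\rho)^{-1/2}.
$$
\end{lem}

\begin{proof}
We may assume $k\geq0$. The function $v(t)=(\sinh t)^{1/2}\Phi_{\la,k}(t)$ solves
$$
v''+qv=0,\qquad q(t)=\la^2-\frac{k^2-\frac14}{\sinh^2t}.
$$
On $[\rho,\infty)$ the function $q$ is monotone and lies between $\frac34\la^2$ and $\frac54\la^2$. The energy $\mathcal E=|v'|^2+q|v|^2$ satisfies $|\mathcal E'|\leq|q'|\mathcal E/q$, so it changes by a factor of at most $\frac53$ on this interval.

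By the connection formula for ${}_2F_1$ at the point $1$, we can rewrite (\ref{Phi}) as
$$
\frac{(s)_k}{(1-s)_k}\frac{\Gamma(1-2s)}{\Gamma(1-s)^2}\,(1-\eta^2)^sF_1+\frac{\Gamma(2s-1)}{\Gamma(s)^2}\,(1-\eta^2)^{1-s}F_2 ,
$$
where $F_1$ and $F_2$ are convergent power series in $1-\eta^2$ with constant term $1$. Both coefficients have squared modulus $(4\pi\la\tanh\pi\la)^{-1}$. Since $1-\tanh^2(t/2)\sim4e^{-t}$, as $t\to\infty$ we have
$$
v(t)=a_+e^{i\la t}+a_-e^{-i\la t}+o(1),\qquad|a_\pm|^2=(2\pi\la\tanh\pi\la)^{-1},
$$
and this expansion can be differentiated. Hence $c\la\leq\mathcal E\leq C\la$ on $[\rho,\infty)$.

The upper bound follows from $q|v|^2\leq\mathcal E$. For the lower bound, let $M$ be the maximum of $|v|$ on $[\rho,\rho+\la^{-1}]$. Taylor's formula and the equation give $|v'(\rho)|\leq4\la M$. Thus $c\la\leq\mathcal E(\rho)\leq18\la^2M^2$.
\end{proof}

In the next lemma we localize a global $L^2$ bound by means of a kernel with small support, as Sogge \cite{So} does for $L^p$ norms.

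\begin{lem}\label{Local}
Let $r\leq1$ be smaller than the injectivity radius of $X$, and suppose that $\la r\geq20$ and $|k|\leq\la r/20$. Then for all $p\in X$
$$
\int_{B_{r/4}(p)}A_k^2\leq C\|\psi\|^2_{L^2(B_r(p))}.
$$
\end{lem}

\begin{proof}
Put $\delta=\|\psi\|_{L^2(B_r(p))}$. By Lemma \ref{Radial} there is $\rho\in[r/5,r/4]$ with $|\Phi_{\la,k}(\rho)|\geq c(\la r)^{-1/2}$. Define
$$
Su(g)=\frac1{2\pi}\int_0^{2\pi}u\big(gz(\rho,\theta)\big)e^{ik\theta}\,d\theta .
$$
The operator $S:L^2(X)\to L^2(\Lambda\backslash G)$ has norm at most $1$. Lemma \ref{Radial} applies to $\Phi_{\la',k}(\rho)$ for every $\la'\geq\la/2$. So by (\ref{Circle}) and (\ref{Isometry}), $S$ has norm at most $C(\la r)^{-1/2}$ on the closed span of the eigenfunctions of frequency at least $\la/2$.

Choose a cutoff $0\leq\chi\leq1$, equal to $1$ on $B_{r/2}(p)$ and supported in $B_{3r/4}(p)$, with $|\nabla\chi|\leq C/r$ and $|\Delta\chi|\leq C/r^2$. Caccioppoli's inequality gives $\|\nabla\psi\|_{L^2(B_{3r/4}(p))}\leq C\la\delta$. Hence
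$$
\|\chi\psi\|_{L^2}\leq\delta,\qquad\|(\Delta-\tfrac14-\la^2)(\chi\psi)\|_{L^2}\leq C\la\delta/r .
$$
By the second bound, the component of $\chi\psi$ along the eigenvalues below $\frac14+\frac14\la^2$ has norm at most $C\delta/(\la r)$. It follows that $\|S(\chi\psi)\|_{L^2}\leq C(\la r)^{-1/2}\delta$.

On the other hand, if $gi\in B_{r/4}(p)$, then the circle of integration lies in $B_{r/2}(p)$. For such $g$ we have $|S(\chi\psi)(g)|=|\Phi_{\la,k}(\rho)|A_k(gi)$, and the lemma follows.
\end{proof}

\section{Proof of the lower bound on the mass}

In this section we prove Theorem \ref{Mass}. Let $R$ be the diameter of $X$ and put $h_0=e^{-2R}/16$. We assume $r\leq r_0$, where $r_0$ is small and depends only on $X$. Let $\nu$ be the largest number of the form $3^{-\ell}$ such that
\begin{equation}\label{nu}
\nu\leq e^{-2R}r/40 ,
\end{equation}
and define $L$ by (\ref{Parameters}). We normalize $\|\psi\|_{L^2(X)}=1$ and put $\delta=\|\psi\|_{L^2(B_r(p))}$. Until the last step of the proof we assume that $\psi$ has frequency $\la\geq L^6$, and we write
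$$
\ka=\la^{-1/2}\leq L^{-3}.
$$

\subsection{Gaussian test functions}

For $x,\xi\in\R$ we define functions of $t\in\R$ by
\begin{align*}
\varphi^+_x(t)&=\exp\Big(-\frac L2(t-x)^2-\frac{t^2}{2L}\Big),\\
\varphi^-_\xi(t)&=\frac1{\sqrt{2\pi}}\int e^{ix\xi}\varphi_x^+(t)\,dx=L^{-1/2}\exp\Big(-\frac{\xi^2}{2L}+i\xi t-\frac{t^2}{2L}\Big).
\end{align*}
With $L_+=L+L^{-1}$ and $L_-=L$, we have $\|\varphi_x^\pm\|_{L^2}^2=(\pi/L_\pm)^{1/2}e^{-x^2/L_\pm}$. Therefore
\begin{equation}\label{Norms}
\int_\R\|\varphi^\pm_x\|^2_{L^2}\,dx=\pi,\qquad\int_{|x|>L}\|\varphi^\pm_x\|^2_{L^2}\,dx\leq\pi e^{-L/2}.
\end{equation}
We transfer these functions to the boundary of $\HH$ by the unitary operator
$$
U\varphi(b)=\ka^{-1/2}e^{i\la(2b+b^2)}\varphi(b/\ka).
$$
For $x\in\R$ and $h>0$ we also put
$$
z_+(x,h)=\ka(x+ih),\qquad z_-(x,h)=\frac1{1+\frac\ka2(x-ih)} .
$$
Both maps $x+ih\mapsto z_\pm(x,h)$ are isometries of $\HH$ onto itself. Geometrically, our test functions correspond to geodesics close to the one joining $0$ and $1$. The position variable records the endpoint near $0$, and the frequency variable records the endpoint near $1$. The next lemma expresses the fact that the geodesics corresponding to $\varphi_x^\pm$ pass close to $z_\pm(x,h)$.

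\begin{lem}\label{Packet}
Let $|x|\leq L$, $h_0\leq h\leq L$ and $z=z_\pm(x,h)$. Then
$$
\sum_{|k|>\la r/20}|\langle U\varphi_x^\pm,e_{z,k}\rangle|^2\leq e^{-2\nu^3L}\|\varphi_x^\pm\|^2_{L^2}.
$$
\end{lem}

\begin{proof}
By direct differentiation, the symmetric operator
$$
W_z=\frac1{2\Im z}\Big(|b-z|^2D_b+(2\la-i)(b-\Re z)\Big)
$$
satisfies $W_ze_{z,k}=ke_{z,k}$. We will estimate its $n$-th power on $U\varphi_x^\pm$, where $n$ is the integer $\nu^3L$.

Put $\mathcal W_\pm=\la^{-1}U^{-1}W_zU$ and $D=D_t$. Conjugation by $U$ turns $b$ into $\ka t$, and $D_b$ into $\la(2+2\ka t+\ka D)$. With $\zeta=1+\frac\ka2(x-ih)$, we find
\begin{align*}
2\ka h\,\mathcal W_+&=\big((\ka t-\ka x)^2+(\ka h)^2\big)(2+2\ka t+\ka D)+(2-i\ka^2)(\ka t-\ka x),\\
\ka h\,\mathcal W_-&=|1-\ka t\zeta|^2(2+2\ka t+\ka D)+(2-i\ka^2)\big(\ka t|\zeta|^2-1-\tfrac12\ka x\big).
\end{align*}
The right hand sides are fixed polynomials in the five quantities $\ka$, $\ka x$, $\ka h$, $\ka t$, $\ka D$, and their constant terms vanish. Their linear parts are $2\ka(t-x)$ and
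$$
-4\ka t+2\ka t+\ka D+2\ka t-\ka x=\ka(D-x).
$$
Thus
\begin{equation}\label{Linear}
h\,\mathcal W_+=t-x+\ka^{-1}\mathcal R_+,\qquad h\,\mathcal W_-=D-x+\ka^{-1}\mathcal R_- .
\end{equation}
Here $\mathcal R_\pm$ are fixed polynomials in the same five quantities. Each of their monomials has total degree at least $2$, and degree at most $3$ in $(t,D)$.

Up to a constant factor, $\varphi^\pm_x(t)$ equals $\exp\big(-\frac{(t-t_0)^2}{2\sigma^2}+i\xi_0t\big)$. For $\varphi_x^+$ we have $\sigma^{-2}=L+L^{-1}$, $\xi_0=0$ and $|t_0-x|\leq L^{-1}$. For $\varphi^-_x$ we have $\sigma^2=L$, $\xi_0=x$ and $t_0=0$. Let $\mathcal P_j$ be the space of products of $\varphi_x^\pm$ with polynomials of degree at most $j$, equipped with the $L^2$ norm. The operators $(t-t_0)/\sigma$ and $\sigma(D-\xi_0)$ map $\mathcal P_j$ to $\mathcal P_{j+1}$ with norm at most $\sqrt{2j+2}$, as one sees by writing them in terms of creation and annihilation operators. For $j<3n$ this norm is at most $\sqrt{6L}\,\nu^{3/2}$.

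It follows that on $\mathcal P_j$, $j<3n$, the operators $t$ and $D$ have norm at most $2L$. Also, the main term in (\ref{Linear}), which is $t-x$ for $\varphi^+_x$ and $D-x$ for $\varphi_x^-$, has norm at most $3\nu^{3/2}$. Each of the five quantities has size at most $2\ka L\leq1$. So for $j\leq3n-3$, the operator $\mathcal W_\pm$ maps $\mathcal P_j$ to $\mathcal P_{j+3}$ with norm at most
$$
h^{-1}\big(3\nu^{3/2}+C\ka L^2\big)\leq4h_0^{-1}\nu^{3/2}.
$$
Here we used $\ka L^2\leq L^{-1}$ and the smallness of $r_0$. Iterating $n$ times gives
$$
\sum_kk^{2n}|\langle U\varphi_x^\pm,e_{z,k}\rangle|^2=\|W_z^nU\varphi_x^\pm\|^2_{L^2}\leq\big(4h_0^{-1}\la\nu^{3/2}\big)^{2n}\|\varphi_x^\pm\|_{L^2}^2 .
$$
Since $\nu\leq r$, we have $4h_0^{-1}\la\nu^{3/2}\leq e^{-1}\la r/20$ when $r_0$ is small. The lemma follows from Chebyshev's inequality.
\end{proof}

We now apply (\ref{Unfold}) with $B=B_{r/4}(p)$. For $|k|\leq\la r/20$ we use Lemma \ref{Local}. For the other $k$ we use Lemma \ref{Packet} together with $\int_XA_k^2=1$. We obtain, for $|x|\leq L$ and $h_0\leq h\leq L$,
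\begin{equation}\label{Hole}
\int_{\{g:\,gz_\pm(x,h)\in B_{r/4}(p)\}}|T(g\cdot U\varphi_x^\pm)|^2\,dg\leq\big(C\delta^2+e^{-2\nu^3L}\big)\|\varphi_x^\pm\|_{L^2}^2 .
\end{equation}

\subsection{Shadows of the ball}

Let $\mathcal H=\{e^{jr/10}:j\in\Z\}\cap[h_0,L]$. When $r_0$ is small, this set has at most $L$ elements. For $g\in\Lambda\backslash G$ define the open sets
$$
E_g^\pm=\big\{x\in\R:\ gz_\pm(x,h)\in B_{r/4}(p)\text{ for some }h\in\mathcal H\big\}.
$$

\begin{lem}\label{Shadow}
For every $g$, the sets $E_g^+$ and $E_g^-$ are $\nu$-thick.
\end{lem}

\begin{proof}
Let $I$ be an interval with center $x_I$ and $\frac14\leq|I|\leq L$. The map $x+ih\mapsto gz_\pm(x,h)$ is a Riemannian covering of $X$ by $\HH$. So $p$ has a preimage $x_0+iy_0$ within distance $R$ of $x_I+ie^{-R}|I|/4$. This forces
$$
|x_0-x_I|\leq\frac{|I|}8,\qquad e^{-2R}\frac{|I|}4\leq y_0\leq\frac{|I|}4 .
$$
Choose $h\in\mathcal H$ with $y_0\leq h\leq e^{r/10}y_0$. If $|x-x_0|\leq ry_0/10$, then $x\in I$ and $d(x+ih,x_0+iy_0)\leq r/5$, so that $x\in E_g^\pm$. These points $x$ form an interval of length $ry_0/5$, which is at least $2\nu|I|$ by (\ref{nu}).
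\end{proof}

\subsection{Proof of Theorem \ref{Mass}}

For $g\in\Lambda\backslash G$ put
$$
f_g(x)=\overline{T(g\cdot U\varphi_x^+)} .
$$
The functional $\varphi\mapsto T(g\cdot U\varphi)$ is a tempered distribution, and every Schwartz seminorm of $\varphi_x^+$ decays rapidly in $x$. Hence $f_g\in L^1\cap L^2$ and
$$
\hat f_g(\xi)=\overline{T(g\cdot U\varphi_\xi^-)} .
$$
By (\ref{Total}) and (\ref{Norms}),
\begin{equation}\label{Average1}
\int\|f_g\|^2_{L^2(\R)}\,dg=\pi,\qquad\int\|\hat f_g\|^2_{L^2(|\xi|>L)}\,dg\leq\pi e^{-L/2}.
\end{equation}
Next we sum (\ref{Hole}) over $h\in\mathcal H$ and integrate over $|x|\leq L$. For $|x|>L$ we use (\ref{Total}) and (\ref{Norms}) instead. By Fubini's theorem, each of the two quantities
$$
\int\|f_g\|^2_{L^2(E_g^+)}\,dg\qquad\text{and}\qquad\int\|\hat f_g\|^2_{L^2(E_g^-)}\,dg
$$
is at most
\begin{equation}\label{Average2}
\pi L\big(C\delta^2+e^{-2\nu^3L}\big)+\pi e^{-L/2}.
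\end{equation}
By Lemma \ref{Shadow} we can apply Proposition \ref{UP} to $f_g$ and $E_g^\pm$ for every $g$. We square the resulting inequality, integrate in $g$, and insert (\ref{Average1}) and (\ref{Average2}). This gives
$$
1\leq Ce^{2\nu^6L}\Big(L\delta^2+Le^{-2\nu^3L}+e^{-L/2}\Big).
$$
When $r_0$ is small, the last two terms contribute at most $\frac12$ to the right hand side. Therefore $\delta\geq e^{-L}$ whenever $\la\geq L^6$.

It remains to treat the eigenvalues $\mu\leq\frac14+L^{12}$. The growth estimates of Donnelly--Fefferman \cite{DF}, which hold on every compact manifold, give
$$
\delta\geq r^{C\sqrt{1+\mu}}\qquad\text{for }0<r\leq\tfrac12 .
$$
For these eigenvalues the right hand side is at least $e^{-L^7}$ when $r_0$ is small. So $\delta\geq e^{-L^7}$ for every eigenfunction. Since $\nu\geq e^{-2R}r/120$, we have $L^7\leq r^{-C/r}$, which proves (\ref{MassEq}) for $r\leq r_0$. For $r_0<r\leq\frac12$ we use $B_r(p)\supset B_{r_0}(p)$ and enlarge $C$. \qed

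\section{The order of vanishing and the nodal length}

To pass from a lower bound on the mass to a doubling estimate we follow \cite{He}. Write $M(\rho)=\sup_{B_\rho(p)}|\psi|$. We use the following consequence of a theorem of Mangoubi \cite[Theorem 3.2]{Ma}. There are $C,\rho_0>0$, depending only on $X$, such that for every eigenfunction of frequency $\la\geq1$,
\begin{equation}\label{Mangoubi}
\log\frac{M(3\rho)}{M(2\rho)}\leq C\Big(1+\la\rho'+\log\frac{M(3\rho')}{M(\rho')}\Big),\qquad0<\rho\leq\rho'\leq\rho_0 .
\end{equation}
We may assume that $\rho_0\leq\frac12$.

\begin{proof}[\textbf{Proof of Theorem \ref{Vanishing}}]
For bounded $\la$ the theorem is contained in \cite{DF}, so let $\la$ be large. Normalize $\|\psi\|_{L^2(X)}=1$. Let $C_0\geq1$ be admissible as the constant in Theorem \ref{Mass}, and put $r=2C_0r(\la)$, which is at most $\rho_0$ for large $\la$. Since $\log(1/r)\leq\log\log\la$, we have $r^{-C_0/r}\leq\la^{1/2}$. The ball $B_r(p)$ has area less than $1$, so Theorem \ref{Mass} gives
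$$
M(r)\geq e^{-\sqrt\la}.
$$
On the other hand, $\sup_X|\psi|\leq C\la^2$ by the Sobolev inequality. So for $\rho\leq\rho_0$ and $\rho'=\max(\rho,r)$,
$$
\log\frac{M(3\rho')}{M(\rho')}\leq C\sqrt\la\leq C\la\rho' .
$$
We apply (\ref{Mangoubi}) with $\rho/2$ and with $3\rho/4$ in place of $\rho$, and get
$$
\log\frac{M(2\rho)}{M(\rho)}\leq\log\frac{M(9\rho/4)}{M(3\rho/2)}+\log\frac{M(3\rho/2)}{M(\rho)}\leq C\la\rho' .
$$
This is (\ref{DoublingEq}). As $\rho\to0$, the left hand side tends to $(\log2)\operatorname{ord}_p\psi$, which gives (\ref{OrderEq}).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{Nodal}}]
The function $u(x,y)=\psi(x)\exp\big(y\sqrt{\frac14+\la^2}\big)$ is harmonic on the real analytic manifold $X\times\R$. Let $\tilde B_\rho$ be the ball of radius $\rho$ about $(p,0)$ in this manifold. For harmonic functions of a real analytic metric, and for $\rho$ small, one has (see \cite{DF, Lin})
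$$
\operatorname{area}\big(\{u=0\}\cap\tilde B_{2\rho}\big)\leq C\rho^2\Big(1+\log\frac{\sup_{\tilde B_{8\rho}}|u|}{\sup_{\tilde B_{4\rho}}|u|}\Big).
$$
The logarithm is at most $C\la\rho+\log(M(8\rho)/M(4\rho))$. By (\ref{DoublingEq}), this is at most $C\la\rho$ when $r(\la)\leq\rho\leq\rho_0/4$. Since $\tilde B_{2\rho}$ contains $B_\rho(p)\times(-\rho,\rho)$, the left hand side is at least $2\rho$ times the nodal length in $B_\rho(p)$. This proves the upper bound.

The lower bound is classical and does not depend on the curvature. By Br\"uning's argument \cite{Br}, every ball of radius $C/\la$ contains nodal length at least $c/\la$. If $\rho_1$ is small, then $\la$ is large, and $B_\rho(p)$ contains at least $c\la^2\rho^2$ disjoint balls of this radius.
\end{proof}

\begin{thebibliography}{HeRi}

\bibitem[BF]{BF} V. Badalucco and L. Franchi, \emph{Fractal uncertainty principle over $\mathbb Q_p$}, arXiv:2607.11534.

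\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem[Br]{Br} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace-Beltrami-Operators}, Math. Z. \textbf{158} (1978), 15--21.

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988), 161--183.

\bibitem[DJ17]{DJ17} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem[DJ18]{DJ18} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018), 297--339.

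\bibitem[DJN]{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022), 361--465.

\bibitem[FUP]{FUP} \emph{A simple proof of the fractal uncertainty principle over $\mathbb R^d$}, preprint, arXiv:2612.35433.

\bibitem[Han]{Han} X. Han, \emph{Small scale quantum ergodicity in negatively curved manifolds}, Nonlinearity \textbf{28} (2015), 3263--3288.

\bibitem[Hel]{Hel} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem[He]{He} H. Hezari, \emph{Applications of small scale quantum ergodicity in nodal sets}, Anal. PDE \textbf{11} (2018), 855--871.

\bibitem[HeRi]{HeRi} H. Hezari and G. Rivi\`ere, \emph{$L^p$ norms, nodal sets, and quantum ergodicity}, Adv. Math. \textbf{290} (2016), 938--966.

\bibitem[JZ]{JZ} L. Jin and R. Zhang, \emph{Fractal uncertainty principle with explicit exponent}, Math. Ann. \textbf{376} (2020), 1031--1057.

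\bibitem[Ko]{Ko} O. Kovrijkine, \emph{Some results related to the Logvinenko-Sereda theorem}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3037--3047.

\bibitem[Lin]{Lin} F.-H. Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. \textbf{44} (1991), 287--308.

\bibitem[Ma]{Ma} D. Mangoubi, \emph{The effect of curvature on convexity properties of harmonic functions and eigenfunctions}, J. Lond. Math. Soc. \textbf{87} (2013), 645--662.

\bibitem[So]{So} C. D. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. \textbf{289} (2016), 384--396.

\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem[Ze]{Ze} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987), 919--941.

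\end{thebibliography}

\end{document}
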